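# Nonnegative Ricci curvature rigidity and the Torelli theorem for ALH\* manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every complete metric with Ric ≥ 0 on the smooth manifold underlying an ALH\* gravitational instanton is hyperkähler. No assumption is made on curvature decay, volume growth or asymptotics. The Torelli theorem of Collins–Jacob–Lin therefore classifies all complete metrics with Ric ≥ 0 on these manifolds. We also show that every complete noncompact manifold with Ric ≥ 0 has an asymptotic cone whose essential dimension is at most its volume growth order.

## 1. Introduction

### Known results

Sun–Zhang [SZ] proved that a nonflat complete noncompact hyperkähler 4-manifold with L² curvature is ALE, ALF, ALG, ALG\*, ALH or ALH\*. Collins–Jacob–Lin [CJL] showed that ALH\* instantons have ten diffeomorphism types. They also proved the Torelli theorem: *if a diffeomorphism between two ALH\* instantons matches the cohomology classes of their hyperkähler triples, then some diffeomorphism matches the triples.* Hein–Sun–Viaclovsky–Zhang [HSVZ] identified these spaces with generalized Tian–Yau spaces on weak del Pezzo surfaces. Lee–Lin [LL] determined the image of the period map.

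Ozuch [Oz, Theorem A and Corollary C] removed the energy hypothesis: *a complete Ricci-flat 4-manifold with b₂ < ∞ has L² curvature.* So the Torelli theorem is known for all complete hyperkähler metrics on the ten manifolds. Li–Zhang [LZ] classified the asymptotic cones of Ricci-flat 4-manifolds with quadratic curvature decay. They deduced that a complete Ricci-flat metric on ℝ⁴ is flat or Taub–NUT.

### New results

We remove both the holonomy hypothesis and the Einstein equation.

A *nilmanifold* will mean N = Γ\𝒩, where Γ is a lattice in 𝒩 = ℝ³ or in the Heisenberg group. A left-invariant framing gives N its *invariant spin structure*.

**Theorem A.** Let X = X₀ ∪ (N×[0,∞)) be a connected spin 4-manifold with b₁(X) = 0. Here X₀ is compact and ∂X₀ = N is a nilmanifold with its invariant spin structure. Then every complete metric on X with Ric ≥ 0 has a nonzero parallel spinor, and so is hyperkähler.

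**Theorem B (Torelli theorem for Ric ≥ 0).** Let X be the smooth manifold underlying an ALH\* gravitational instanton.

1. Every complete metric g on X with Ric ≥ 0 is an ALH\* gravitational instanton. Its hyperkähler triple ω_g is unique up to SO(3).
2. Two such metrics g, g′ are isometric if and only if F\*[ω_g] = A[ω_{g′}] in H²(X;ℝ)³ for some diffeomorphism F and some A ∈ SO(3).

For example, every complete metric with Ric ≥ 0 on the complement of a smooth cubic in ℂP², or on {x³+y³+z³=1} ⊂ ℂ³, is hyperkähler. Neither manifold has a complete metric of positive Ricci curvature. The analogous statements for ALE and ALF manifolds are false, as T\*S² and ℝ⁴ show.

One step of the proof holds in all dimensions. The *essential dimension* of a measured Ricci limit is the integer k such that the tangent cone at almost every point is ℝᵏ [CN].

**Theorem C.** Let M be complete and noncompact with Ric ≥ 0, and put
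$$V(R)=\operatorname{Vol}B_R(x_0),\qquad v=\liminf_{R\to\infty}\frac{\log V(R)}{\log R}.$$
Then some asymptotic cone of M has essential dimension at most v.

Ye [Ye] proved a result of this kind when all asymptotic cones are metric cones. To my knowledge Theorems A, B and C are new.

### Outline and notation

Sections 2 and 3 give an asymptotic cone of X of dimension at most 2. Sections 4 and 5 use it to find short loops in the end. Twisting by a flat line bundle that is nontrivial on these loops opens a spectral gap (Section 6), so the Dirac operator on a large ball has an index. If there is no parallel spinor, this index vanishes for small twists. Rokhlin's formula makes it odd for twists of order two, which is a contradiction (Section 7).

From Section 3 on, (X,g) is as in Theorem A. We fix x₀ in the interior of X₀ and put r = d(x₀,·) and E = N×(0,∞). Thus π₁E = Γ. Let L = H₁(N;ℤ)/torsion, which has rank 2 or 3.

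For primitive β ∈ H¹(N;ℤ) = Hom(Γ,ℤ) we have ker β ≅ ℤ². The class β is Poincaré dual to a torus T_β with fundamental group ker β. This torus is an orbit of an abelian subgroup of 𝒩. Its induced spin structure is therefore the translation-invariant one, and
$$\operatorname{Arf}(T_\beta)=1.\tag{1.1}$$

We pass to subsequences without comment.

## 2. Proof of Theorem C

Let p_t be the heat kernel of M, and write d = d(x,y) and r = d(x₀,·). We use the standard estimates [LY, Da, Ko]:
$$\begin{gathered}p_t+t^{1/2}|\nabla p_t|+t|\partial_tp_t|+t^{3/2}|\nabla\partial_tp_t|\le \frac{Ce^{-d^2/Ct}}{\operatorname{Vol}B_{\sqrt t}(x)},\\ p_t\ge \frac{e^{-Cd^2/t}}{C\operatorname{Vol}B_{\sqrt t}(x)},\qquad |\nabla\log p_t|\le \frac{C}{\sqrt t}\Big(1+\frac d{\sqrt t}\Big).\end{gathered}\tag{2.1}$$

Put q_s(x) = p_s(x,x) and n_s = −2s ∂_s log q_s. Define
$$\Pi_s(z)=2\int_0^s\!\!\int_M\frac{\nabla_zp_\tau(x,z)\otimes\nabla_zp_{s-\tau}(x,z)}{q_s(x)}\,dx\,d\tau,\qquad F_s=2n_s-|\Pi_s|^2 .$$
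By (2.1), n_s and Π_s are bounded by a dimensional constant. On ℝᵏ we have n_s = k and Π_s is the metric, so F_s = k.

These definitions make sense on limit spaces and do not depend on the normalization of the measure. Let 𝒞 be the compact space of normalized pointed measured limits (Y,m,o) of complete noncompact manifolds of dimension dim M with Ric ≥ 0.

**Lemma 2.1.** For a > 0, the function 𝒟_a(Y) = ∫ F_a p₁(o,·) dm is continuous on 𝒞 and bounded independently of a. As a → 0 it converges pointwise to the essential dimension k(Y).

*Proof.* Along a convergent sequence in 𝒞, the heat kernels and their time derivatives converge locally uniformly. The heat kernels also converge strongly in H^{1,2}, so inner products of their gradients converge strongly in L¹ [AHT, AHPT, AH]. The function |Π_a|² is an integral of products of two such inner products. The bounds (2.1) control these inner products, the spatial tails and the endpoints of the τ-integrals uniformly. This gives continuity.

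Let P_a be the heat semigroup of Y. Then P_aF_a(z) is the value of 𝒟₁ on Y, rescaled by a^{−1/2} and based at z. So it tends to 𝒟₁(ℝᵏ) = k for almost every z. With ρ = p₁(o,·),
$$\mathcal D_a(Y)=\int (P_aF_a)\rho\,dm+\int F_a(\rho-P_a\rho)\,dm\longrightarrow k.\qquad\square$$

On M, put
$$\rho=p_t(x_0,\cdot),\qquad d\mu=\rho\,d\mathrm{vol},\qquad Z=-\nabla\log\rho,\qquad H=2t\nabla Z.$$
Then ∂_tρ = −div(ρZ). The entropy S(t) = −∫ log ρ dμ equals log V(√t) + O(1), by (2.1). The entropy formulas [Ni] give
$$S'=I:=\int|Z|^2d\mu=\int\operatorname{div}Z\,d\mu,\qquad 0\le tI\le C,\qquad 2t(tI)'\le 2tI-\|H\|^2,$$
where ‖·‖ is the norm of L²(μ).

Choose t_j → ∞ such that the radii √t_j realize the liminf v. Write ⟨f⟩_j = (log t_j)⁻¹ ∫₁^{t_j} f dt/t. Then ⟨2tI⟩_j → v, and hence
$$\limsup_j\,\langle\|H\|^2\rangle_j\le v.\tag{2.2}$$

Fix a small a > 0 and put s = at. We use a commutator identity of the kind used by Bruè–Semola [BS]. Let f = p_τ(x,·) and h = p_{s−τ}(x,·). Integration by parts, justified by (2.1) when a is small, gives
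$$\frac d{d\tau}\int h\,Z(f)=\int 2\nabla Z(\nabla f,\nabla h)+h\langle\nabla\operatorname{div}Z,\nabla f\rangle .$$
The integral on the left tends to ½Z(q_s)(x) as τ → s. It tends to −½Z(q_s)(x) − q_s div Z(x) as τ → 0. Therefore
$$\big(Z(q_s)+q_s\operatorname{div}Z\big)(x)=\int_0^s\!\!\int \Big(2\nabla Z(\nabla f,\nabla h)+h\langle\nabla\operatorname{div}Z,\nabla f\rangle\Big)\,dz\,d\tau.\tag{2.3}$$

Multiply (2.3) by 2tρ(x)/q_s(x) and integrate in x. For a fixed small ε > 0, the last estimate in (2.1) gives
$$\Big|\frac{\rho(x)}{\rho(z)}-1\Big|\le C\frac{d(x,z)}{\sqrt t}\exp\frac{\varepsilon r(z)^2+Cd(x,z)^2}{t}.$$
So the first term on the right of (2.3) contributes ∫⟨H,Π_s⟩dμ + O(√a ‖H‖). The second contributes at most
$$Ct\sqrt s\int|\nabla\operatorname{div}Z|\,e^{\varepsilon r^2/t}d\mu\le C\sqrt a\,(1+\|H\|).$$
The last inequality follows from div Z = |Z|² − ∂_t log ρ, the bounds (2.1) and Cauchy–Schwarz.

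Let Φ(t) = ∫ log q_{at} dμ. Then 2tΦ′ = ∫ (−n_s + 2tZ(log q_s)) dμ, so
$$2t(\Phi+S)'=\int\big(\langle H,\Pi_s\rangle-n_s\big)d\mu+O\big(\sqrt a(1+\|H\|)\big).$$
For fixed a, the function Φ+S is bounded in t, by (2.1) and volume doubling. Hence the average of the left side tends to zero. Using |H|² ≥ 2⟨H,Π_s⟩ − |Π_s|² and (2.2), we obtain
$$\limsup_j\Big\langle\int F_{at}\,d\mu\Big\rangle_j\le v+C\sqrt a .$$

The inner integral is the value of 𝒟_a on (M, t⁻¹g, x₀). The averages ⟨·⟩_j thus define probability measures on 𝒞. These subconverge to a probability measure ℙ that is supported on asymptotic cones of M and does not depend on a. By Lemma 2.1, ∫𝒟_a dℙ ≤ v + C√a. Letting a → 0 gives ∫ k dℙ ≤ v, which proves Theorem C. ∎

## 3. The volume growth of X

**Proposition 3.1.** The volume growth order of X satisfies v ≤ 5/2.

*Proof.* We use Gromov's μ-bubbles [Gr]. Suppose v > 5/2 and fix a small ε > 0. By [LY], the Green function U with pole x₀ exists, and for large r
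$$U\le C\int_r^\infty \frac{t\,dt}{V(t)}\le Cr^{2-v+\varepsilon}.$$
For 0 < δ ≤ 1, the metric g_δ = (U+δ)²g on N×[0,∞) is complete and has nonnegative scalar curvature. Its geometry near ∂X₀ is bounded independently of δ.

Choose R arbitrarily large with V(2R) ≤ R^{v+ε}, and put δ = R^{2−v}. By the coarea formula, some g-ball Ω₀ about x₀ with radius in [R,2R] has g_δ-perimeter at most CR^{5−2v+4ε}. This tends to zero as R → ∞.

Work with g_δ from now on. Take a smooth proper function ϱ ≥ 0 on the end with |dϱ| ≤ 1, and a large regular value ℓ. Put h = 3/(ℓ−ϱ) on {ϱ < ℓ}, so that h² − 2|dh| > 0. Minimize
$$\operatorname{Per}(\Omega)+\int_{\Omega\setminus X_0}h$$
over sets with X₀ ⊂ Ω ⋐ X₀ ∪ {ϱ < ℓ}. Level sets of ϱ near ℓ are barriers, so a minimizer exists. Comparison with Ω₀ shows that its perimeter is arbitrarily small when R, and then ℓ, are large.

Near ∂X₀ the minimizer is an almost minimizer of perimeter, with uniform constants. The lower density estimate therefore keeps its boundary Σ out of a fixed collar of ∂X₀. So Σ is a smooth closed hypersurface homologous to N, with mean curvature −h. The second variation formula and the Gauss equation give, for φ ≠ 0,
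$$\int_\Sigma|\nabla\varphi|^2+\tfrac12\mathrm{scal}_\Sigma\,\varphi^2\ \ge\ \tfrac12\int_\Sigma(h^2-2|dh|)\varphi^2>0 .$$
Hence every component of Σ admits a metric of positive scalar curvature. But some component maps to the nilmanifold N with nonzero degree. This contradicts [GL]. ∎

## 4. An asymptotic cone and its cover

**Lemma 4.1.** X has an asymptotic cone (Y,m,o) such that either (Y,o) = ([0,∞),0), or Y has essential dimension 2 and Y∖{o} is connected.

*Proof.* By Theorem C and Proposition 3.1, some asymptotic cone has essential dimension 1 or 2. In dimension 1 it is a line or a half-line [KL]. The same is true whenever o is a cut point, because geodesics do not branch [De]. A half-line blows down to ([0,∞),0), which is then also an asymptotic cone.

It remains to treat the case in which (X,R_i⁻²g,x₀) converges to a line. Let r_i = r/R_i. For suitable ε_i → 0, the annulus {ε_i ≤ r_i ≤ 2} splits into a left and a right part. Choose points q₋ and q₊ in these parts with r_i = 1.

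Define a map X → ℝ/ℤ that winds once as r_i goes from 1/3 to 2/3 in the right part, and is constant elsewhere. It winds once along the path from q₋ to q₊ formed by minimizing geodesics through x₀. It winds zero times along any path from q₊ to q₋ in {r_i > ε_i}. Since b₁(X) = 0, no path of the second kind exists.

As X has one end, one of q₋, q₊ lies in a bounded component of {r_i > ε_i}. Rescale X by the supremum of r on that component. In the limit, o is a cut point with a bounded side. So the limit is a half-line. ∎

Fix this cone, of essential dimension k ∈ {1,2}. Write it as the limit of X_i = (X,R_i⁻²g), and put r_i = r/R_i. Let Ẽ_i be the universal cover of E with the rescaled metric.

**Lemma 4.2.** There are c > 0 and points x̃_i ∈ Ẽ_i over {1 ≤ r_i ≤ 2} with Vol B_{1/100}(x̃_i) ≥ c.

*Proof.* This is Gromov's argument for the systolic inequality. By residual finiteness, choose a finite cover N′×(0,∞) of E in which every loop of length at most 1/2 meeting A′ = {1 ≤ r_i ≤ 2} is null-homotopic. Balls of radius 1/100 centred in A′ then have the same volume as their lifts to Ẽ_i.

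Suppose all these volumes are below a small universal constant c. By the width–volume inequality of Guth, in the form for compact metric spaces in [Pa], the Urysohn 3-width of A′ is at most 1/100. So A′ has an open cover by sets of diameter at most 1/50 whose nerve P has dimension at most 3.

Short loops are null-homotopic and N′ is aspherical. Hence the projection A′ → N′ factors through P up to homotopy. The function r_i factors through P up to an error of 1/10. So (pr, r_i): A′ → N′×ℝ has degree zero over N′×{3/2}. But its degree there is one. ∎

Take the equivariant limit of the regions of Ẽ_i reachable from x̃_i by paths of bounded length along which r_i stays bounded away from zero. We obtain a connected, locally compact length space W and a closed nilpotent group G of isometries, the limit of Γ. The group G acts properly, with quotient map π: W → Y∖{o}.

By Lemma 4.2 and volume comparison, W is locally a noncollapsed Ricci limit. We use Cheeger–Colding theory only on relatively compact balls, where its proofs apply unchanged.

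Fix a small universal ε > 0 and a much smaller δ₀ > 0. Call a ball B ⊂ W *good* if 200B is relatively compact and ℋ⁴(100B) exceeds 1−δ₀ times the Euclidean value. Write B_i for approximating balls in Ẽ_i. We need three known facts.

- **(W1)** Concentric sub-balls of good balls are good. The centres of good balls form an open connected set ℛ of full measure [CC, Part I; Part II, §3].
- **(W2)** If B is good, then 10B_i carries a harmonic ε-splitting map to ℝ⁴. Every such splitting map on 5B_i is an almost isometry, has invertible differential on 4B_i, and is uniformly bi-Hölder there [CJN, Theorem 7.2 and the proof of Theorem 7.10]. We call limits of splitting maps *charts*. Charts are injective on 4B.
- **(W3)** For any chart u, a set of points w of positive measure satisfies d(w,w′) ≤ 2|u(w)−u(w′)| for all w′ near w. This is the usual maximal function estimate for splitting maps [CC, Part III].

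By the Cheng–Yau estimate, a harmonic map uniformly close to a splitting map is again a splitting map on a smaller ball, with slightly larger ε. So an average of u∘g over elements g ∈ G near the identity is again a chart.

**Lemma 4.3.** G is a Lie group of dimension 4−k. Over m-almost every point of Y the stabilizers are trivial. If the orbit of w has dimension j, then
$$\liminf_{t\to0}\ t^{j-4}\,m(B_t(\pi w))>0.\tag{4.1}$$

*Proof.* Let K ⊂ G be a compact subgroup that moves the points of 10B by a sufficiently small fraction of the radius, where B is good. Averaging a chart over K gives a K-invariant injective map. So K fixes B pointwise.

An isometry of ℝ⁴ that fixes a ball is trivial. Hence K satisfies the same hypothesis on any good ball that contains B and has at most twice its radius. Chaining such balls and using (W1), we find K = 1. Thus G has no small subgroups, and it is a Lie group.

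The same argument, applied at a density point, shows that a nontrivial element of finite order has a null fixed set. A nilpotent Lie group has only countably many torsion elements, and every nontrivial stabilizer contains a nontrivial one. So ℋ⁴-almost every stabilizer is trivial.

Next we compare measures, as in [KW]. Let x̃ ∈ Ẽ_i lie over x, and let n be the number of γ ∈ Γ with d(x̃,γx̃) ≤ 2s. Each point of B_s(x) has at most n lifts in B_s(x̃), and at least n lifts in B_{3s}(x̃). In the limit, for fixed small s,
$$\pi_*(\mathcal H^4|_{B_s(w)})\le C\,m,\qquad m|_{B_s(\pi w)}\le C\,\pi_*(\mathcal H^4|_{B_{3s}(w)}).\tag{4.2}$$
So null sets correspond. Also m(B_t(πw)) is bounded above and below by constant multiples of the volumes of t-neighbourhoods of fixed compact pieces of the orbit.

A piece of a j-dimensional orbit has positive j-dimensional Hausdorff content. It therefore contains at least ct^{−j} points that are 2t-separated. This proves (4.1).

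For m-almost every y, the ratio m(B_t(y))/tᵏ has a finite positive limit [CC, AHT]. So (4.1) gives k ≤ 4 − dim G.

For the reverse inequality, average a chart against a smooth bump function near the identity of G. This gives a chart u such that g ↦ u(gw) is smooth near the identity. By (W3), g ↦ gw is locally Lipschitz for a set of w of positive measure. At these points m(B_t(πw)) ≤ Ct^{4−dim G}. Hence k ≥ 4 − dim G. ∎

## 5. Short loops

Call a sequence γ_i ∈ Γ *small* if it converges to the identity of G. Fix w ∈ W with trivial stabilizer and points w_i → w, and put |γ| = d(w_i,γw_i) in Ẽ_i. Then γ_i is small exactly when |γ_i| → 0.

**Proposition 5.1.** One of the following holds.

- **(a)** There are small sequences γ_i, γ_i′ whose images in L are linearly independent, and the image of γ_i is not in 2L.
- **(b)** There is a small sequence γ_i whose image in L is primitive.

*Proof.* Suppose first that Y = [0,∞). A regular level set of a smoothing of r_i, near the value π(w), is homologous to N. It lies in a ball of radius o(1) about the projection of w_i.

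Let Δ ⊂ Γ be the image of the fundamental group of this ball. Then H₃(Δ) → H₃(Γ) is onto, so Δ = Γ. Thus Γ is generated by small elements, and (a) holds.

Now suppose k = 2. The identity component G₀ then has dimension 2. Choose η > 0 such that d(w,gw) ≤ 2η implies g ∈ G₀. Let S_i = {γ : |γ| ≤ η}, and let Γ_i be the group it generates.

The connected group G₀ is generated by any neighbourhood of the identity. So if γ_i → g ∈ G₀ and η′ > 0, then γ_i is eventually a product of boundedly many elements with |·| ≤ η′. In particular γ_i ∈ Γ_i. By compactness, Γ_i is generated by elements with |·| ≤ η_i, for some η_i → 0.

**Step 1: a normalization.** Suppose we are given homomorphisms of Γ_i onto free abelian groups of a fixed rank d. Choose d elements of S_i whose images span the largest volume. Let φ_i: Γ_i → ℝᵈ give coordinates in this basis. By Cramer's rule, φ_i(S_i) ⊂ [−1,1]ᵈ.

Every fixed power of a small sequence eventually lies in S_i, so φ_i tends to zero on small sequences. Hence the φ_i subconverge to a continuous homomorphism φ: G₀ → ℝᵈ. Its image is connected and contains a basis, so φ is onto. Thus d ≤ 2, and φ is an isomorphism if d = 2.

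Apply this to the image of Γ_i in L. If Γ is Heisenberg, then d ≠ 2. Otherwise two small generators would have a small nontrivial central commutator c_i. The first power of c_i with |·| ≥ η/2 would then converge to a nontrivial element of ker φ.

So in all cases d < rank L. There is therefore a primitive β_i ∈ H¹(N;ℤ) with
$$\Gamma_i\subset\Lambda_i:=\ker\beta_i\cong\mathbb Z^2.$$

From now on φ_i and φ denote the normalization of the identity map of the free abelian group Γ_i. Its rank is at least one, so G₀ is noncompact and all orbits have positive dimension.

At points with trivial stabilizer, (4.1) holds with j = 2. On the remaining m-null set it holds with j ≥ 1. The density theorem for Hausdorff measures gives
$$\mathcal H^3(Y)=0.\tag{5.1}$$

**Step 2: Γ_i = Λ_i.** Choose a compact set C ⊂ W whose interior covers {1/2 ≤ r ≤ 5}. By properness, the elements of G that move some point of C by at most a small fixed constant lie in finitely many components of G. The pigeonhole principle, applied to powers, gives δ > 0 with the following property for large i:

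(∗) If γ ∈ Γ moves a point of the approximation of C by at most 20δ, then a positive power of γ lies in Γ_i. In particular β_i(γ) = 0.

Take a δ-net in A = {1 ≤ r ≤ 4} ⊂ Y. Let P be the finite complex whose simplices are the subsets of the net of diameter at most 5δ. Partitions of unity give a Lipschitz map κ: A → P, and maps κ_i: {1 ≤ r_i ≤ 4} → P converging to κ. By (∗), on this annulus β_i = κ_i\*b_i for some b_i ∈ H¹(P;ℤ).

Fix Lipschitz maps a_j: P → S¹ representing a basis of H¹(P;ℤ), and put f_j = (a_j∘κ, r). By (5.1) and Eilenberg's inequality, almost every fibre of f_j over S¹×(2,3) has ℋ¹-measure zero. Such a fibre is totally disconnected. Choose one for each j.

Let F_{ij} ⊂ E be nearby regular fibres of smooth approximations to (a_j∘κ_i, r_i). They are closed oriented surfaces. The diameters of their components tend uniformly to zero, since Hausdorff limits of connected sets are connected. Write b_i = Σ n_{ij}[a_j]. Poincaré duality in E gives
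$$\pm[T_{\beta_i}]=\sum_j n_{ij}[F_{ij}]\quad\text{in }H_2(E)=H_2(\Gamma).\tag{5.2}$$

Up to conjugacy, the fundamental group of each component maps into a subgroup Δ generated by elements that move a point near C by o(1). By (∗), Δ ⊂ Λ_i and rank Δ ≤ rank Γ_i. The class of the component comes from H₂(Δ). Since [T_{β_i}] has infinite order, (5.2) forces rank Γ_i = 2.

Thus φ: G₀ → ℝ² is an isomorphism, and all orbits have dimension 2. By (4.1), the m-null set of points with nontrivial stabilizer is ℋ²-null. So we may choose the fibres of the f_j to avoid it. Then the generators of each Δ are small, and Δ ⊂ Γ_i.

The image of H₂(Γ_i) in H₂(Γ) is generated by [Λ_i:Γ_i]·[T_{β_i}]. So (5.2) gives Γ_i = Λ_i.

If Γ = ℤ³, then Λ_i is a direct summand of rank 2 generated by small elements, and (a) holds.

**Step 3: the Heisenberg case.** We first claim that any sequence γ_i ∈ Λ_i with φ_i(γ_i) → 0 is small. Write γ_i as a product of elements with |·| ≤ η_i. These commute, and their images under φ_i tend uniformly to zero. By the Steinitz rearrangement lemma, we can order them so that φ_i tends uniformly to zero on all partial products.

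Suppose |γ_i| ≥ η′ for some η′ ∈ (0,η). Then the first partial product with |·| ≥ η′ converges to a nontrivial element of ker φ. This is impossible, and the claim follows.

Let z generate the centre of Γ, and extend it to a basis x_i, z of Λ_i. The image of x_i in L is primitive. Some small generator of Λ_i has the form x_i^{m_i}z^{l_i} with m_i ≠ 0.

By (5.2), b_i ≠ 0. So b_i is nonzero on one of a fixed finite set of edge loops of P. Lifting that loop gives a sequence in Γ that converges in G and on which β_i is nonzero. Its commutator with x_i^{m_i}z^{l_i} is small and is a nonzero power of z. Hence φ_i(z) → 0.

Choose integers j_i with |j_i − l_i/m_i| ≤ 1. Then φ_i(x_iz^{j_i}) → 0. By the claim x_iz^{j_i} is small, and (b) holds. ∎

## 6. A spectral gap for twisted spinors

For θ ∈ H¹(N;ℝ), choose a closed representative α_θ depending linearly on θ, and pull it back to E. Fix a cutoff χ that is 0 near X₀ and 1 on N×[1,∞). On the spinor bundle of X put
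$$\nabla^\theta=\nabla+\sqrt{-1}\,\chi\alpha_\theta,$$
and let D_θ be the associated Dirac operator. Let λ_i(θ) be the infimum of ‖∇^θψ‖/‖ψ‖, computed on X_i, over nonzero ψ supported in {r_i < 3}.

**Proposition 6.1.** Let γ_i be small. After passing to a subsequence, there is a sign σ = ±1 such that λ_i(θ_i) → ∞ whenever exp(√−1 θ_i(γ_i)) stays a definite distance from σ.

*Proof.* The group Γ acts on the pulled-back spinor bundle of Ẽ_i. We have no curvature bound, so we study this action using frames built from splitting maps.

Let B be good, and let u_i be orientation-preserving splitting maps on 10B_i. The harmonic maps u_i∘γ_i − u_i tend to zero uniformly on 9B_i. By Cheng–Yau, so do their gradients on 8B_i. Hence
$$u_i^t=(1-t)u_i+t\,u_i\circ\gamma_i,\qquad 0\le t\le1,$$
are all splitting maps on 5B_i. By (W2), their gradients orthonormalize to frames eᵗ on 4B_i.

Again by (W2), loops in 2B_i are contractible in 4B_i. So on 2B_i the frames lift to spin frames ẽᵗ, continuously in t. Since e¹ = γ_i\*e⁰, there is a single sign σ_{B,i} with γ_i\*ẽ⁰ = σ_{B,i} ẽ¹ on B_i.

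Let ζ be a smooth function of the Gram matrix of du_i. Take it to be 1 when this matrix is within 1/10 of the identity, and 0 when it is not within 1/5. Multiply the orthonormal basis of spinors defined by ẽ⁰ by ζ, obtaining spinors ξ₁,…,ξ₄. They have three properties.

- |ξ_a| ≤ 1, and |∇ξ_a| ≤ C|Hess u_i| is bounded in L².
- They are orthonormal outside a fraction 10⁻⁴ of B_i.
- γ_i\*ξ_a − σ_{B,i}ξ_a → 0 uniformly on B_i.

The last property holds because eᵗ − e⁰ → 0, uniformly in t, wherever the Gram matrix is within 1/4 of the identity.

Let ψ_i be any spinors bounded in W^{1,2}(2B_i). The functions f_i = ⟨ψ_i,ξ_a⟩ are bounded in W^{1,1}. By the (1,1)-Poincaré inequality they are within O(s), in L¹, of their averages over s-balls. For fixed s these averages are equicontinuous. So f_i∘γ_i − f_i → 0 in L¹(B_i), and therefore
$$\langle\gamma_i^*\psi_i-\sigma_{B,i}\psi_i,\ \xi_a\rangle\to0\quad\text{in }L^1(B_i).\tag{6.1}$$

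Suppose B ⊂ B′ are good and the radius of B′ is at most twice that of B. Apply (6.1) to the spinors ξ′_a constructed on B′. Both families are orthonormal on most of B_i, so σ_{B,i} = σ_{B′,i} for large i. By (W1), the signs of any two good balls eventually agree. Pass to a subsequence on which this common sign is a constant σ.

Now suppose that exp(√−1 θ_i(γ_i)) stays away from σ while λ_i(θ_i) stays bounded. Normalize the measure of X_i. Choose ψ_i supported in {r_i < 3} with ‖ψ_i‖ = 1 and ‖∇^{θ_i}ψ_i‖ ≤ C. By Kato's inequality and Rellich's theorem for converging spaces [GMS], |ψ_i| converges in L² to a function f on Y with ‖f‖ = 1.

Lift ψ_i to Ẽ_i and remove the flat twist by a gauge transformation. By the count of lifts leading to (4.2), the resulting spinors ψ̃_i are locally bounded in W^{1,2}, and |ψ̃_i| → f∘π locally in L². They satisfy
$$\gamma_i^*\tilde\psi_i=e^{\sqrt{-1}\,\theta_i(\gamma_i)}\tilde\psi_i .$$
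By (6.1), f∘π vanishes on at least half of every good ball. By the Lebesgue density theorem it vanishes almost everywhere. Then (4.2) and m({o}) = 0 give f = 0, a contradiction. ∎

## 7. The index argument

The next lemma uses a standard idea from quantitative K-theory; compare [GXY].

**Lemma 7.1.** There is a universal constant c\* with the following property. Let D be a spinᶜ Dirac operator on a closed 4-manifold, and let h be a 1-Lipschitz function. Suppose that
$$\|D\psi\|\ge c^*\|\psi\|\tag{7.1}$$
for all ψ supported in {|h| < 1}. Then there are integers ι₋ and ι₊ such that:

1. ι₋ + ι₊ = ind D⁺.
2. ι₋ depends only on the data over {h < 1}, and ι₊ only on the data over {h > −1}.
3. Both are constant under continuous deformations of the connection that preserve the hypothesis.
4. ι₋ = 0 if (7.1) holds for all ψ supported in {h < 1}.
5. ι₋ is even if D is a spin Dirac operator over {h < 1}. Likewise ι₊ is even if this holds over {h > −1}.

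*Proof.* Let Q be the chirality involution. For a compact self-adjoint operator B with Q+B invertible, let n(B) be the spectral flow of Q+tB from t = 1 to t = 0. It is locally constant in B and additive under direct sums.

Put f(x) = (x−√−1λ)/(x+√−1λ) − 1. Then Q + Qf(D) is a self-adjoint involution. Decomposing into eigenspaces of D² gives n(Qf(D)) = ind D⁺.

Convolve f with a fixed real even Schwartz function of integral one whose Fourier transform is supported in (−1/2,1/2). Call the result f₀. Fix a universal λ ≥ 3 so large that |f − f₀| ≤ 1/100. Since f₀(−x) is the complex conjugate of f₀(x), the operator B = Qf₀(D) is self-adjoint. It is compact and has propagation at most 1/2.

Let χ₀ be a cutoff that equals 1 on {|h| ≤ 1/2}, is supported in {|h| < 1}, and has |dχ₀| ≤ 3. Applying (7.1) to χ₀(D+√−1λ)⁻¹ψ gives ‖χ₀f(D)‖ ≤ 4λ/c\*. Take c\* = 400λ.

Let P₋ and P₊ be multiplication by the indicator functions of {h < 0} and {h ≥ 0}, and put B_± = P_±BP_±. By finite propagation P₊BP₋ = P₊χ₀BP₋, which has norm at most 2/100. So Q+B₋+B₊ is within 3/100 of the involution Q+Qf(D).

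Define ι_± = n(B_±). Then (1) is immediate, (2) follows from finite propagation, and (3) follows from norm continuity. Under the hypothesis of (4), the same cutoff estimate gives ‖B₋‖ ≤ 2/100, so ι₋ = 0.

For (5), four-dimensional spinors carry an antilinear bundle isometry J with J² = −1 that commutes with Q and D. Then JQ anticommutes with D, so it commutes with Q and with the relevant B_±. Since (JQ)² = −1, all eigenspaces crossing zero have even dimension. ∎

### Proof of Theorem A

Take a compact domain Ω = X₀ ∪ (N×[0,ℓ]) containing {r_i ≤ 5}. Extend the metric of X_i and the operator D_θ from Ω to a closed spinᶜ manifold, for example the double of Ω. Put h = min(r_i−2, 2) on Ω, and h = 2 elsewhere.

For large i, the twisting connection is flat on {|h| < 1} = {1 < r_i < 3}. Since scal ≥ 0, the Lichnerowicz formula gives (7.1) on this annulus whenever λ_i(θ) ≥ c\*. For such θ put ι_i(θ) = ι₋. By Lemma 7.1, this integer does not depend on the extension, and it is constant along paths of such θ.

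**Step 1: parity.** *When they are defined, ι_i(0) is even, and ι_i(πβ) is odd for every primitive β ∈ H¹(N;ℤ).*

The first statement is Lemma 7.1(5). For the second, let 𝔰 be the invariant spin structure on N. Where χ = 1, the operator D_{πβ} is the spin Dirac operator for the spin structure 𝔰+β. Close up Ω by a compact spin manifold bounding (−N, 𝔰+β), and call the resulting spinᶜ manifold M. Then ι₊ is even.

The class c₁ of M is represented by a multiple of dχ∧α_β, whose square vanishes. Hence ind D⁺ = −sign(M)/8. By additivity of the signature, sign(M) is congruent modulo 16 to the difference of the Rokhlin invariants of 𝔰 and 𝔰+β.

By Rokhlin's formula, this difference is 8 times the Arf invariant of an oriented surface dual to β [KT, §4]. By (1.1), sign(M) ≡ 8 mod 16. So ind D⁺ is odd, and therefore ι₋ is odd.

**Step 2: the sign.** *The sign in Proposition 6.1 is +1.*

Suppose σ = −1. Since rank L ≥ 2, there is a primitive β_i with β_i(γ_i) = 0. Proposition 6.1 gives λ_i(tβ_i) → ∞, uniformly for t ∈ [0,π]. So ι_i(0) = ι_i(πβ_i) for large i, contradicting Step 1.

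**Step 3: small twists.** Assume that X has no nonzero parallel spinor. The dimension of the space of parallel spinors is nonincreasing along an exhaustion by connected domains. So there is a compact connected domain C ⊃ supp dχ that carries none. By Rellich's theorem,
$$\int_C|\nabla\psi|^2\ge c\int_C|\psi|^2$$
for some c > 0. The same holds for ∇^θ with θ small, after reducing c.

The curvature of the twist is supported in C and has size O(|θ|). So the Lichnerowicz formula gives τ ∈ (0,1) such that
$$\|D_\theta\psi\|^2\ge\tfrac12\|\nabla^\theta\psi\|^2\qquad\text{for }|\theta|\le\tau\text{ and compactly supported }\psi.$$
Here |θ| is the Euclidean norm given by a fixed basis of L. The inequality is scale invariant. By Lemma 7.1(4),
$$\iota_i(\theta)=0\quad\text{if }|\theta|\le\tau\text{ and }\lambda_i(\theta)\ge 2c^*.\tag{7.2}$$

**Step 4: conclusion.** Take γ_i and γ_i′ from Proposition 5.1, with γ_i′ = γ_i in case (b). Let Θ_i be the set of θ for which at least one of θ(γ_i), θ(γ_i′) has distance at least τ from 2πℤ. By Proposition 6.1 and Step 2, λ_i → ∞ uniformly on Θ_i.

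The image of γ_i in L is a nonzero integer vector. So there is θ_i with |θ_i| ≤ τ and θ_i(γ_i) = τ. By (7.2), ι_i(θ_i) = 0 for large i.

In case (b), choose a primitive β_i with β_i(γ_i) = 1. The segment from θ_i to πβ_i lies in Θ_i.

In case (a), choose a primitive β_i with β_i(γ_i) odd, so that πβ_i ∈ Θ_i. The set Θ_i is the preimage, under a linear surjection onto ℝ², of the complement of a lattice of disjoint open squares. It is therefore path connected.

In both cases ι_i(πβ_i) = ι_i(θ_i) = 0, contradicting Step 1. So X has a nonzero parallel spinor. Its holonomy then lies in one of the two SU(2) factors of Spin(4), and g is hyperkähler. ∎

## 8. Proof of Theorem B

The manifold X is the complement of a smooth anticanonical curve in a weak del Pezzo surface, and it has finite fundamental group [HSVZ]. Its end is N×[0,∞), where N is a Heisenberg nilmanifold.

The given hyperkähler structure (I,J,K) defines a spin structure on X. On a cross-section with unit normal ν, it induces the spin structure of the framing (Iν,Jν,Kν). On the model end this framing is left-invariant. So Theorem A applies, and every complete metric g with Ric ≥ 0 is hyperkähler.

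The metric g is not flat, since otherwise its universal cover would be ℝ⁴, its finite fundamental group would be trivial, and X would be ℝ⁴. By [Oz] it has L² curvature, so it belongs to one of the six classes of [SZ]. Of these, only ALH\* has a nonabelian torsion-free nilpotent fundamental group at infinity. Hence g is ALH\*.

Since g is not flat, exactly one of the bundles Λ^± is flat. So the triple is unique up to SO(3). This proves (1), and also the "only if" part of (2).

Conversely, suppose F\*[ω_g] = A[ω_{g′}]. Rotate the triples so that their classes correspond under F. A further simultaneous rotation makes the first class of each triple vanish on the end, as it does for the Calabi ansatz. The Torelli theorem of [CJL] now gives a diffeomorphism matching the triples, and this is an isometry. ∎
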